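# Krull's problem on factorial power series rings: the Noetherian case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Noetherian rings $R$ for which $R[[t]]$ is a unique factorization domain, with no restriction on dimension, characteristic or formal fibres. If $R\supset\mathbb Q$, the condition is that $R$ be factorial, satisfy $(S_3)$, and have rational singularities in codimension two. This answers the localization question of Danilov and Lipman for all Noetherian $\mathbb Q$-algebras. We also show that Danilov's conjecture on geometric factoriality is true for excellent local rings and false for Noetherian local rings in general.

## 1. Introduction

Elliott [Ell] describes factorization in $R[[t]]$ when $R$ is a principal ideal domain, by relating it to the completions of $R$. Behind that work lies Krull's question [K]: if $R$ is a UFD, is $R[[t]]$ a UFD? Samuel [Sa] showed that the answer is yes for regular rings and no in general. Since then the problem has been to determine when it is yes. We do this for all Noetherian rings.

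Following Danilov, a Noetherian normal domain $R$ has *discrete class group* (DCG) if the injection $\mathrm{Cl}(R)\to \mathrm{Cl}(R[[t]])$ is bijective. So $R[[t]]$ is a UFD exactly when $R$ is a UFD with DCG.

### Previous results

- Danilov [D2] characterized DCG for excellent $\mathbb Q$-algebras. He asked whether DCG passes to localizations, and proved this for those rings.
- Lipman [L4], completing work of Samuel and Danilov, proved that $R$ has DCG if its localizations of depth two do. He recorded the localization question as open.
- Paran [P] studied Noetherian UFDs $R$ with $R[[t]]$ factorial. He proved that the height-two localizations are pseudo-rational and, if $R\supset \mathbb Q$, that $R$ has depth at least three at *maximal* ideals of height at least three. He gave a Witt vector criterion for excellent UFDs of dimension at most three. He also stated a criterion for all Noetherian $\mathbb Q$-UFDs of dimension at most three, leaving dimension four open. The sufficiency half of that last criterion needs a correction; see Remark 7.1.

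### New results

We need three notions.

A two-dimensional normal local domain $S$ is *pseudo-rational* if every projective birational $S$-scheme is dominated by a normal proper birational $S$-scheme $X$ with $H^1(X,\mathcal O_X)=0$. It is *rational* if it has a resolution $X$ with $H^1(X,\mathcal O_X)=0$. By Lipman [L1, L3], $S$ is rational if and only if it is pseudo-rational and its completion is normal.

The *partial completions* of $R$ at a prime $\mathfrak p$ are the local rings
$$\bigl(R[[t]]/(a-st)\bigr)_{(\mathfrak p,t)},\qquad 0\ne a\in\mathfrak p,\quad s\in R\setminus\mathfrak p .$$
They have the same completion as $R_\mathfrak p$, so they are normal if that completion is normal.

Let $S$ be a local ring of depth at least two, with punctured spectrum $U$. In residue characteristic zero, we say that $S$ satisfies **(W)** if $\operatorname{depth}S\ge3$. In residue characteristic $\ell>0$, (W) means that
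$$H^1(U,W_n\mathcal O_U)\to H^1(U,\mathcal O_U)$$
is zero for some $n$, where $W_n$ denotes $\ell$-typical Witt vectors. Depth at least three always implies (W).

**Theorem A.** *A Noetherian normal domain $R$ has DCG if and only if:*

1. *for every prime $\mathfrak p$ of height two, $R_\mathfrak p$ is pseudo-rational and the partial completions at $\mathfrak p$ are normal;*
2. *for every prime $\mathfrak p$ of height at least three, $R_\mathfrak p$ satisfies* (W).

*Condition 1 may be replaced by "$R_\mathfrak p$ is rational" at every $\mathfrak p$ that has residue characteristic zero, or is maximal, or for which $R_\mathfrak p$ has normal completion.*

**Theorem B.** *Let $R$ be a Noetherian $\mathbb Q$-algebra. Then $R[[t]]$ is a UFD if and only if $R$ is a UFD, $R$ satisfies $(S_3)$, and $R_\mathfrak p$ is rational for every $\mathfrak p$ of height two. Moreover, DCG passes to all localizations for Noetherian normal $\mathbb Q$-algebras, and for excellent normal domains of any characteristic.*

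Theorem B follows at once from Theorem A, since rationality and (W) depend only on $R_\mathfrak p$. By [T], the same criteria decide whether $R[[t_1,\dots,t_n]]$ is a UFD.

Call a local ring *geometrically factorial* if its strict henselization is a UFD. Samuel conjectured that $R[[t]]$ is a UFD for every complete local UFD $R$. After this was disproved, Danilov [D1] conjectured that geometric factoriality passes from $R$ to $R[[t]]$. See [L2] for special cases. The conjecture is listed as open in [P].

**Theorem C.** *If $R$ is an excellent, geometrically factorial local ring, then $R[[t]]$ is geometrically factorial. There is a three-dimensional geometrically factorial Noetherian local $\mathbb C$-algebra $R$ such that $R[[t]]$ is not a UFD.*

We do not treat non-Noetherian rings. One case of the localization question also remains: we do not know whether DCG forces a normal completion at nonmaximal height-two primes of positive residue characteristic.

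### Method

The main difficulty is that $R_\mathfrak p[[t]]$ is not a localization of $R[[t]]$. A divisor class over $R_\mathfrak p$ may involve series whose denominators grow arbitrarily fast. Section 3 gives two ways to make the denominators grow only geometrically, so that rescaling $t$ removes them. One uses smoothness and the other uses infinitesimal rigidity. Sections 4 and 5 show that together they suffice.

The formal line bundles of Section 2 go back to Grothendieck and Danilov. Nilpotents and conductors in the completion are used as obstructions at maximal ideals in [P, §§3–4].

## 2. Formal line bundles

In Sections 2–6, $R$ is a Noetherian normal domain and $\mathfrak p$ is a prime of height at least two. Put
$$A=R[[t]],\quad P=(\mathfrak p,t),\quad S=R_\mathfrak p,\quad \mathfrak m=\mathfrak pS,\quad T=\widehat S,\quad B=S[[t]].$$
The maps $A_P\to B\to T[[t]]$ are completions, hence faithfully flat. The *dimension* of a prime means the dimension of the quotient by it. We use the standard inequality
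$$\operatorname{depth}\Lambda\le\operatorname{depth}\Lambda_Q+\dim\Lambda/Q \tag{1}$$
for Noetherian local rings $\Lambda$. In particular, the associated primes of a local ring of depth at least two have dimension at least two.

Let $U=\operatorname{Spec}S\setminus\{\mathfrak m\}$, viewed inside $V(t)\subset\operatorname{Spec}B$. Let $U_n=U\times\operatorname{Spec}\mathbb Z[t]/(t^n)$, so that $\Gamma(U_n,\mathcal O)=S[t]/(t^n)$. A closed subset of $\operatorname{Spec}B$ disjoint from $U$ has dimension at most one.

A *formal line bundle* is a compatible system of line bundles $L_n$ on $U_n$ with $L_1$ trivial. Since units lift, the system is trivial as soon as each $L_n$ is. A finite $B$-module $M$ is *admissible* if it is invertible at every point of $U$ and $M|_U$ is trivial. It then defines a formal line bundle $\widehat M$. The same definitions apply over $T$.

**Lemma 2.1.** *Let $M$ be an admissible $B$-module.*

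(a) *$\widehat M$ is trivial if and only if $M^{**}$ is free.*

(b) *If $R$ has DCG and $M$ is extended from a finite $R[[t/s]]$-module for some $s\in R\setminus \mathfrak p$, then $\widehat M$ is trivial.*

*Proof.* (a) A trivialization gives a map $M\to\varprojlim\Gamma(U_n,\mathcal O)=B$ that is an isomorphism at the points of $U$. Its kernel and cokernel have dimension at most one. As $\operatorname{depth}B\ge3$, they have codimension at least two by (1). So $M^{**}\cong B$. The converse is clear.

(b) Since $B=S[[t/s]]$, we may assume $s=1$. DCG gives $M^{**}\cong\mathfrak a\otimes_RB$ for a divisorial ideal $\mathfrak a$ of $R$. Then $\mathfrak a|_U$ is trivial, so $\mathfrak a_\mathfrak p$ is free. ∎

**Lemma 2.2.** *All formal line bundles are trivial if and only if $S$ satisfies* (W).

*Proof.* We must decide when $\varprojlim H^1(U,G_n)$ vanishes, where $G_n=1+t\mathcal O_U[t]/(t^n)$. In residue characteristic zero, the logarithm identifies this group with a product of copies of $H^1(U,\mathcal O)=H^2_\mathfrak m(S)$.

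In residue characteristic $\ell$, the Artin–Hasse decomposition identifies it with a product of copies of $H=\varprojlim H_n$, where $H_n=H^1(U,W_n\mathcal O)$. There are exact sequences
$$0\to H_{n-1}\xrightarrow{V}H_n\to H_1 .$$
Let $Z_n$ be the image of the last map. If some $Z_n$ is zero, then $H=VH$, so $H=0$.

Conversely, the $Z_n$ form a descending chain of submodules of the Artinian module $H_1$. So they are constant for $n\ge N$, say. We claim that for $x\in H_{N+j}$, the image of $x$ in $H_{j+1}$ lifts to every level. For $j=0$ this is the choice of $N$. For $j>0$, subtract from $x$ an element coming from an arbitrarily high level and having the same image in $H_1$. The difference is $Vx'$, and induction applies to $x'$. Hence the system is Mittag-Leffler and $H\to Z_N$ is onto. So $H=0$ implies $Z_N=0$. ∎

**Lemma 2.3.** *If $H^2_\mathfrak m(S)$ has finite length, then every formal line bundle is $\widehat M$ for some admissible $M$.*

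*Proof.* Let $\delta_n:\Gamma(L_n)\to H^1(U,\mathcal O)$ be the obstruction to lifting a section to $L_{n+1}$. Since $\delta_{n+1}(tx)=\delta_n(x)$, the images of the $\delta_n$ increase. They are therefore constant for $n\ge c$, say. So any section of $L_n$ lifts after a correction divisible by $t^{n-c}$.

Put $M=\varprojlim\Gamma(L_n)$. It follows that $M/tM\subset S$ is the image of $\Gamma(L_{c+1})$. This ideal generates $\mathcal O_U$, because $U$ is quasi-affine. The module $M$ is $t$-adically separated and $t$-torsion-free. Hence it is finite and admissible, and $\widehat M=(L_n)$. ∎

**Lemma 2.4** (compare [P, §3]). *Every admissible $T[[t]]$-module $M'$ is extended from an admissible $B$-module.*

*Proof.* For $i\ge1$ we have $H^i(U,\mathcal O)=H^i(U_T,\mathcal O)$. The sequences
$$0\to H^1(\mathcal O)\to H^1(G_{n+1})\to H^1(G_n)\to H^2(\mathcal O)$$
then give $H^1(U,G_n)=H^1(U_T,G_n)$. So $\widehat{M'}$ is the pullback of a formal line bundle $(L_n)$ over $S$. The isomorphisms can be made compatible because units lift. Formal gluing [St, Tag 05ES] of $L_n$ with $M'/t^nM'$ gives compatible finite $S[t]/(t^n)$-modules. Take their limit. ∎

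The next lemma is a case of Boutot's form of the Ramanujam–Samuel theorem [Bo].

**Lemma 2.5.** *Let $(\Lambda,\mathfrak n)$ be a Noetherian local ring of depth at least two, and $Q$ a maximal ideal of $\Lambda[t]$ over $\mathfrak n$. Let $\Lambda'$ be a Noetherian local ring with the same completion as $\Lambda[t]_Q$. Then a reflexive $\Lambda'$-module $M$ that is invertible on the punctured spectrum is free.*

*Proof.* Complete $\Lambda$ and adjoin a root of a monic lift of the generator of $Q$ modulo $\mathfrak n$. By this faithfully flat base change we may assume that $\Lambda$ is complete and $\Lambda'=\Lambda[[u]]$.

Choose $\sigma\in M$ generating $M$ at $\mathfrak n\Lambda'$, and let $D$ be its zero scheme on the punctured spectrum. By Weierstrass preparation, a distinguished polynomial kills $M/\sigma\Lambda'$. So $D$ is a closed subscheme of $V\times\mathbb A^1$, finite over $V=\operatorname{Spec}\Lambda\setminus\{\mathfrak n\}$.

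The fibres of $\Lambda\to\Lambda'$ are integral, and their generic points specialize to $\mathfrak n\Lambda'$. So $\sigma$ is a nonzerodivisor on each fibre, and $D$ is flat over $V$. As $V$ is connected, $D$ is cut out by a monic polynomial with coefficients in $\Gamma(V,\mathcal O)=\Lambda$. Thus $M$ is trivial on the punctured spectrum, hence free. ∎

## 3. Bounding denominators

Call $f\in B$ *convergent* if $f\in s^{-1}R[[t/s]]$ for some $s\in R\setminus\mathfrak p$.

**Lemma 3.1.** *Let $\Phi$ be a finite system of polynomials over $S[t]$ in $N$ unknowns. Let $\rho\in B[[z_1,\dots,z_m]]^N$ satisfy $\Phi(\rho)=0$, and let $J=\Phi'(\rho(0))$ be the Jacobian matrix. Suppose that*
$$t^c\ker J\subset\operatorname{im}\rho'(0)$$
*for some $c$. Then $\rho(z)$ is convergent for some $z\in tB^m$, which may be taken divisible by any given power of $t$.*

*Proof.* By Artin–Rees, enlarge $c$ so that $Jv\equiv0 \pmod{t^{c+1}}$ implies $v\in\ker J+tB^N$. Fix any $n_0\ge2c+2$. Translating the unknowns by polynomials and clearing denominators, we may assume that $\rho(0)\equiv0\pmod{t^{n_0}}$ and that $\Phi$ has coefficients in $R[t]$.

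Let $J_0$ be $\Phi'(0)$ modulo $t^{c+1}$, a map of finite free $R[t]/(t^{c+1})$-modules. Choose $s\in R\setminus\mathfrak p$ killing the kernel of $\operatorname{coker}J_0\to(\operatorname{coker}J_0)_\mathfrak p$.

Starting from $z^{(n_0)}=0$, we construct $z^{(n)}\in t^{n_0-c}B^m$ such that
$$\rho(z^{(n)})=\xi+t^ny,\qquad \xi=\sum_{n_0\le j<n}x_jt^j,\qquad s^{j-c-1}x_j\in R^N,\quad y\in B^N .$$
Given $z^{(n)}$, Taylor's formula shows that $t^n$ divides $\Phi(\xi)$ and that
$$J_0y\equiv-t^{-n}\Phi(\xi)\pmod{t^{c+1}} .$$

The coefficients of $\Phi(\xi)$ in degrees at most $n+c$ are $R$-linear combinations of products of entries of $x_{j_1},\dots,x_{j_d}$, where each $j_i<n$ and $\sum j_i\le n+c$. For such a product,
$$\textstyle\sum_i(j_i-c-1)\le n-c-2 .$$
This is clear for $d\le1$. For $d\ge2$ the sum is at most $n+c-2(c+1)$.

By the choice of $s$, there is therefore $y'\in s^{-(n-c-1)}R[t]^N$ with $J(y'-y)\equiv0\pmod{t^{c+1}}$. Choose $v\in\ker J$ with $v\equiv y'-y\pmod t$, and write $t^cv=\rho'(0)\gamma$. Put $z^{(n+1)}=z^{(n)}+t^{n-c}\gamma$. Since $\rho'(z^{(n)})\equiv\rho'(0)\pmod{t^{c+1}}$ and $2(n-c)>n$,
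$$\rho(z^{(n+1)})\equiv\rho(z^{(n)})+t^nv\equiv\xi+t^ny'\pmod{t^{n+1}} .$$
This completes the induction. Take $z=\lim z^{(n)}$. ∎

Let $E\subset B$ be the henselization of $S[t]$ along $(t)$. Applying the lemma with $m=0$ to étale systems recovers Eisenstein's theorem: *every element of $E$ is convergent.*

**Proposition 3.2.** *Suppose $R$ has DCG. If $M$ is admissible and invertible outside $V(\mathfrak mB)$, then $\widehat M$ is trivial.*

*Proof.* Take an exact sequence $F_2\to F_1\to F_0\to M\to0$ with the $F_i$ finite free. It is a $B$-point $\bar x$ of the scheme $Y=\{\Phi=0\}$ of pairs of matrices $(d_1,d_2)$ with $d_1d_2=0$. Put $r_1=\operatorname{rk}F_0-1$ and $r_2=\operatorname{rk}F_1-r_1$.

Let $Y^\circ$ be the open set where $\operatorname{rk}d_i\ge r_i$ for both $i$. It parametrizes a rank $r_2$ subbundle of $F_1$, a surjection from $F_2$ onto it, and a locally split injection of the quotient into $F_0$. So $Y^\circ$ is smooth, and $\operatorname{coker}d_1$ is invertible on it. The point $\bar x$ maps the complement of $V(\mathfrak mB)$ into $Y^\circ$.

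We claim that $\bar x$ is a $t$-adic limit of points of $Y(E)$. We use Elkik's theorem [Elk, Théorèmes 1 and 2]. Let $\mathcal H$ be her Jacobian ideal, which cuts out the nonsmooth locus of $Y$. For a Noetherian henselian pair $(E,I)$ and an integer $h$, there is $r$ with the following property. If $n$ is large, $\Phi(x)\equiv0 \pmod{I^n}$ and $I^h\subset\mathcal H(x)$, then $x$ is congruent modulo $I^{n-r}$ to a solution in $E$.

Take $I=t\mathfrak mE$, and choose $h$ with $I^hB\subset\mathcal H(\bar x)$. Adjoin to $\Phi$ finitely many unknowns and equations expressing this inclusion. The ring $E/\mathfrak m^nE$ is the henselization of the excellent ring $(S/\mathfrak m^n)[t]$ along $(t)$. By Artin approximation [St, Tag 0AH5], the enlarged system has a solution in $E/\mathfrak m^nE$ that agrees with the given one modulo $t^n$.

Now $E/t^nE=B/t^nB$ and $t^nE\cap\mathfrak m^nE=I^n$. So these data glue to a solution $x$ modulo $I^n$ with $x\equiv\bar x\pmod{t^n}$. For $n>h$, Nakayama's lemma gives $I^h\subset\mathcal H(x)$. Elkik's theorem proves the claim.

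For any $n\geq 1$, take $x\in Y(E)$ with $x\equiv\bar x \pmod {t^n}$. It maps $U$ into $Y^\circ$, so the $B$-module $M'=\operatorname{coker}d_1(x)$ is admissible. As $x$ is convergent, $\widehat{M'}$ is trivial by Lemma 2.1(b). Since $M'/t^nM'\cong M/t^nM$ and $n$ is arbitrary, $\widehat M$ is trivial. ∎

## 4. Singular curves in the completion

Write $S_{a,s}$ for the partial completion $(A/(a-st))_P$. Its $t$-adic completion $\bar S=B/(a-st)$ is the $a$-adic completion of $S$. Both rings have completion $T$.

**Proposition 4.1.** *Suppose $R$ has DCG. Let $\varphi$ be an element of the total quotient ring of $S_{a,s}$ that is integral over $S_{a,s}$. Suppose that no nonmaximal prime contains both $t$ and $(S_{a,s}:\varphi)$. Then $\varphi\in S_{a,s}$.*

*Proof.* Let $A_0$ be the image of $A$ in $S_{a,s}$. After multiplying $\varphi$ by a unit, $C=A_0[\varphi]$ is finite over $A$, hence $t$-adically complete. Put
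$$\tau=t(1+t\varphi),$$
so that $\tau C=tC$. Let $\psi:A\to C$ be the continuous $R$-algebra map with $t\mapsto\tau$. It is finite, because $C/\tau C$ is finite over $R$. For either of the two $A$-module structures,
$$C\otimes_AB=\varprojlim\,(C/t^nC)_\mathfrak p=\bar S[\varphi]=:\bar C .$$
By flatness, the kernel $\mathfrak j$ of the induced map $\psi:B\to\bar C$ is extended from $A$.

On $U$ we have $\bar C/\tau\bar C=\mathcal O_U/a\mathcal O_U$, by the hypothesis on $\varphi$. Also $\tau$ is a nonzerodivisor on $\bar C$. Hence $\psi$ is surjective at the points of $U$, and $\mathfrak j$ is admissible with $\mathfrak j|_U=a\mathcal O_U$. By Lemma 2.1, $\mathfrak j^{**}=fB$ for some $f$. We may normalize $f=a-tg(t)$ with $g\in B$.

The ideal $N=\psi(f)\bar C$, viewed as a $B$-module through $\psi$, vanishes at the points of $U$. So $N/\tau N=N/tN$ has finite length. Thus $N$ has dimension at most one over $\bar S$. But $N$ lies in the total quotient ring of $\bar S$, so $N=0$ by (1). Therefore
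$$st=a=\tau g(\tau)\quad\text{in }\bar C .$$
Cancelling $t$ shows that $g(0)$ is a unit. So the series $s^{-1}tg(t)$ is invertible under composition, and $\tau$ is a power series in $t$ over $S$. Hence $t^2\varphi\in\bar S$.

The ideal $(\bar S:\varphi)$ now contains a power of the maximal ideal. As $\operatorname{depth}\bar S\ge2$, we get $\varphi\in\bar S$. Faithful flatness gives $\varphi\in S_{a,s}$. ∎

Let $\mathfrak q$ be a one-dimensional prime of $T$. It contains a nonzerodivisor. Put $\Gamma=\bigcup_n(T:\mathfrak q^n)$, inside the total quotient ring. Then $\Gamma/T=H^1_\mathfrak q(T)$, and $\Gamma_\mathfrak q$ is the ring of functions on the punctured spectrum of $T_\mathfrak q$.

A *pinching* along $\mathfrak q$ is a finite $T$-algebra $C$ with $T\subsetneq C\subset\Gamma$. Since $\operatorname{depth}T\ge2$, the only associated prime of $C/T$ is $\mathfrak q$. So the conductor $\mathfrak c=(T:C)$ is $\mathfrak q$-primary. Clearing denominators shows that every finite $T_\mathfrak q$-subalgebra of $\Gamma_\mathfrak q$ other than $T_\mathfrak q$ is the localization of a pinching. We consider three types:

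- *nilpotent*: some $\varphi\in C\setminus T$ has $\varphi^2\in\mathfrak c$;
- *unramified*: $(\Omega_{C/T})_\mathfrak q=0$;
- *full*: $C_\mathfrak q=\Gamma_\mathfrak q$.

We also need one observation. Let $S'$ be a Noetherian local ring with completion $T$ that surjects onto $T/\mathfrak q$, and put $\mathfrak q_0=\mathfrak q\cap S'$. Then $S'/\mathfrak q_0$ is complete, and hence so is each $S'/\mathfrak q_0^n$. Therefore
$$\mathfrak q_0T=\mathfrak q,\qquad S'/\mathfrak q_0^n=T/\mathfrak q^n\quad\text{for all } n. \tag{2}$$
For $a\in\mathfrak p\setminus\mathfrak q$ this applies to $S'=B/(a-t)$, because $S$ surjects onto the Artinian ring $T/(\mathfrak q,a)$. If $\mathfrak p$ is maximal, then $R$ already surjects onto that ring, and (2) applies to $S'=S_{a,1}$.

**Proposition 4.2.** *If $R$ has DCG, then $T$ has no nilpotent, unramified or full pinching.*

*Proof.* Let $C$ be such a pinching, and choose $a\in\mathfrak p\setminus\mathfrak q$.

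**The nilpotent case.** Put $\theta=\varphi/a^k$ and
$$L_\pm=(1\pm t\theta)\,T_a[t]+\mathfrak c_a[t]\subset C_a[t].$$
The product $L_+L_-$ lies in $T_a[t]$. It contains $1-t^2\theta^2$ and $\theta^4$, hence also $1$. So $L_+$ is invertible. It equals the structure sheaf away from $V(\mathfrak q)$, so it extends to a line bundle $L$ on $U_T\times\mathbb A^1$, trivial at $t=0$.

If $L$ is trivial modulo $t^2$, it has there a generator $1+t\eta$ with $\eta\in\Gamma(U_T,C)$ and $\eta\equiv\theta \pmod{T_a}$. The module $\Gamma(U_T,C)$ is finite over $T$ by local duality, since all associated primes of $C$ have dimension at least two. The elements $\varphi/a^k$ do not all lie in one finite submodule of $(C/T)_a$. So $L$ is nontrivial modulo $t^2$ for some $k$.

Extend $L$ to a finite $T[t]$-module, tensor with $T[[t]]$, and descend by Lemma 2.4. The result is admissible and invertible outside $V(\mathfrak mB)$. This contradicts Proposition 3.2.

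**The unramified and full cases.** Put $\bar S=B/(a-t)$. By (2), $H^1_{\mathfrak q_0}(\bar S)=H^1_\mathfrak q(T)$. So $C$ descends to a pinching of $\bar S$ of the same type. From now on $C,\Gamma,\mathfrak c,\mathfrak q$ refer to $\bar S$.

*A system of equations.* Choose generators $w_i$ of $\mathfrak c$ with $w_1$ a nonzerodivisor, and module generators $\varphi_1,\dots,\varphi_k$ of $C$. Put $u_{li}=\varphi_lw_i\in\bar S$. Write $C=\bar S[X_1,\dots,X_k]/(G_\nu)$, with $X_l\mapsto\varphi_l$ and finitely many $G_\nu$ of degree at most two.

Regard the $w_i$, the $u_{li}$, and all coefficients of the $G_\nu$ in degrees at most two as unknowns. They satisfy the following polynomial system $\Phi$ over $\mathbb Z$:
$$u_{li}w_j=u_{lj}w_i,\qquad w_1^2\,G_\nu(u_{11}/w_1,\dots,u_{k1}/w_1)=0 .$$

*Its tangent vectors.* Let $(\delta w,\delta u,\delta G)$ be a tangent vector over $\bar S$ at this solution. Let $\delta\varphi_l$ be the resulting variation of $u_{l1}/w_1$. Then
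$$w_i\,\delta\varphi_l=\delta u_{li}-\varphi_l\,\delta w_i,\qquad \sum_l\frac{\partial G_\nu}{\partial X_l}(\varphi)\,\delta\varphi_l=-\delta G_\nu(\varphi). \tag{3}$$
The first equation gives $\delta\varphi_l\in\Gamma$. The second shows that $d\varphi_l\mapsto\delta\varphi_l$ defines a map $\Omega_{C/\bar S}\to\Gamma/C$. In both cases this map vanishes at $\mathfrak q$, so its image is killed by a power of $t$.

The module $\Theta$ of tangent vectors is finite. So for some $c$, every vector in $t^c\Theta$ has all $\delta\varphi_l\in C$. For such a vector, (3) gives $\varphi_l\,\delta w_i\in\bar S$ for all $l$, that is, $\delta w_i\in\mathfrak c$.

*A family realizing them.* Let $\delta_1,\dots,\delta_m$ generate $t^c\Theta$. Put
$$w_i(z)=w_i+\sum_j z_j\delta_jw_i,\qquad\varphi_l(z)=\varphi_l+\sum_j z_j\delta_j\varphi_l,\qquad u_{li}(z)=\varphi_l(z)w_i(z)\in\mathfrak c[z].$$
The value of $G_\nu+\sum z_j\delta_jG_\nu$ at $\varphi(z)$ lies in $(z)^2C[[z]]$. The $\varphi_l(z)$ generate $C[[z]]$ over $\bar S[[z]]$. So we can make this value zero by subtracting a linear form in $X$ with coefficients in $(z)^2$. We obtain a family $\rho$ of solutions over $\bar S[[z]]$ with $\operatorname{im}\rho'(0)=t^c\Theta$.

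Lift $\rho$ to $\tilde\rho$ over $B[[z]]$, and consider the system $\Phi(x)=(a-t)h$ over $B$. It has the family of solutions
$$x=\tilde\rho(z)+(a-t)z',\qquad h=\Phi(x)/(a-t),$$
with parameters $z,z'$. A tangent vector is determined by its $x$-component, so this family satisfies the hypothesis of Lemma 3.1.

*Conclusion.* We find arbitrarily small $z\in t\bar S^m$ such that $w_1(z)$ and the $u_{l1}(z)$ are images of convergent series. They then lie in a partial completion $S_{a,s}\subset\bar S$, formed with the variable $t/s$. For small $z$, the element $w_1(z)$ is a nonzerodivisor and the $\varphi_l(z)$ generate $C$. So some $\varphi=u_{l1}(z)/w_1(z)$ lies in $C\setminus\bar S$.

By faithful flatness, $\varphi$ is integral over $S_{a,s}$ and $(S_{a,s}:\varphi)\bar S\supset\mathfrak c$. Since $a\notin\mathfrak q$, this contradicts Proposition 4.1. ∎

## 5. Necessity in Theorem A

Assume that $R$ has DCG.

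**Step 1. If $\mathfrak a$ is a two-dimensional associated prime of $T$, then $T_\mathfrak a$ is a field.**

Write $\mathfrak a=\operatorname{Ann}\varepsilon$. If $T_\mathfrak a$ is not a field, then $\varepsilon\in\mathfrak a$, so $\varepsilon^2=0$. Choose a one-dimensional prime $\mathfrak q\supset\mathfrak a$ and a nonzerodivisor $b\in\mathfrak q$. Then $\varepsilon/b^k\in\Gamma_\mathfrak q$, because $\mathfrak q$ is minimal over $(\mathfrak a,b^k)$. For large $k$ this element is not in $T_\mathfrak q$. This gives a nilpotent pinching, contrary to Proposition 4.2.

**Step 2. If $\operatorname{ht}\mathfrak p\ge3$, then $H^2_\mathfrak m(S)$ has finite length.**

Suppose first that $T$ has a two-dimensional associated prime. By Step 1 it is minimal. The punctured spectrum of $T$ is connected, since $\operatorname{depth}T\geq 2$. So the union of the two-dimensional components meets the union of the larger components at a one-dimensional prime $\mathfrak q$. The punctured spectrum of $T_\mathfrak q$ is disconnected. A nontrivial idempotent of $\Gamma_\mathfrak q$ gives an unramified pinching, which is impossible.

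Let $K$ be the Matlis dual of $H^2_\mathfrak m(T)=H^2_\mathfrak m(S)$. By local duality, for a prime $\mathfrak q$ of dimension $d$, the Matlis dual of $K_\mathfrak q$ is $H^{2-d}_\mathfrak q(T_\mathfrak q)$. The previous paragraph therefore gives $\dim K\le1$.

If a one-dimensional prime $\mathfrak q$ were in the support of $K$, then $\Gamma_\mathfrak q/T_\mathfrak q$ would have finite nonzero length. This would give a full pinching. Hence $K$ has finite length, and
$$\operatorname{depth}T_\mathfrak q\ge2\quad\text{whenever }\dim T/\mathfrak q=1. \tag{4}$$

**Step 3. If $\operatorname{ht}\mathfrak p\ge3$, then $S$ satisfies (W).**

By Lemma 2.3, any formal line bundle is $\widehat M$ for an admissible $M$, which we may take reflexive. Suppose $M\otimes_BT[[t]]$ is not invertible at a prime $Q\not\supset\mathfrak m$. Then $Q$ has dimension one, and the module is invertible at all smaller primes.

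Since $Q\not\subset\mathfrak mT[[t]]$, the prime $Q$ contains a distinguished polynomial. So $\mathfrak q=Q\cap T$ has dimension one, and $T[[t]]_Q$ has the same completion as $T_\mathfrak q[t]$ at a maximal ideal over $\mathfrak q$. This contradicts (4) and Lemma 2.5.

Thus $M$ is invertible outside $V(\mathfrak mB)$. Proposition 3.2 and Lemma 2.2 give (W).

**Step 4. If $\operatorname{ht}\mathfrak p=2$, the partial completions are normal.**

We have $S_{a,s}/(t^n)=S/(a^n)$ for all $n$. So $S_{a,s}$ is regular at its nonmaximal primes containing $t$. Proposition 4.1 therefore shows that it is integrally closed in its total quotient ring. A nilpotent element is then divisible by every power of $t$, hence zero. So $S_{a,s}$ is normal.

**Step 5. If $\operatorname{ht}\mathfrak p=2$, then $S$ is pseudo-rational.**

By Step 1, $T$ is reduced. By Rees's theorem, every projective birational $S$-scheme then has a finite normalization $X$. The map $X\to\operatorname{Spec}S$ is an isomorphism over $U$, and $H^2(X,\mathcal O_X)=0$. The scheme $X_B=X\times_SB$ is normal, because all its closed points lie on the normal Cartier divisor $V(t)=X$.

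Let $h\in H^1(X,\mathcal O_X)$. The first-order deformation $1+th$ of $\mathcal O_X$ extends to all orders. By Grothendieck's existence theorem it comes from a line bundle $L$ on $X_B$. Apply Proposition 3.2 and Lemma 2.1(a) to $\Gamma(X_B,L)$. They show that $L$ is trivial outside $V(\mathfrak m)$.

So $L$ is given by a combination of the prime divisors $Z\times_SB$, where $Z$ runs through the exceptional curves of $X$. Hence $L$ is the pullback of a reflexive sheaf on $X$. Restricting to $t=0$ shows that this sheaf is trivial. Thus $h=0$.

**Step 6. The last assertion of Theorem A.**

Rationality implies condition 1. It remains to show that DCG forces $T$ to be normal when $\mathfrak p$ has height two and is maximal or has residue characteristic zero. As $T$ is Cohen–Macaulay, we must show that $T_\mathfrak q$ is regular for each one-dimensional prime $\mathfrak q$.

If $\mathfrak p$ is maximal, this follows from Step 4 and (2).

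In residue characteristic zero, suppose $T_\mathfrak q$ is not regular, and let $\mathfrak n=\mathfrak qT_\mathfrak q$. Then $C'=(\mathfrak n:\mathfrak n)$ is a finite subalgebra of $\Gamma_\mathfrak q$ that strictly contains $T_\mathfrak q$ and has conductor $\mathfrak n$. If $C'/\mathfrak n$ is not reduced, we get a nilpotent pinching. If it is reduced, it is étale over the residue field, and we get an unramified pinching. Both are impossible. ∎

## 6. Sufficiency in Theorem A

Assume conditions 1 and 2, and let $M$ be a reflexive $A$-module of rank one. We begin with the usual reduction [D2, L4].

The $R$-module $M/tM$ is torsion-free of rank one. Also $M$ is free at the primes $(\mathfrak r,t)$ with $\operatorname{ht}\mathfrak r\le1$, since $A$ is regular there. After twisting by a class from $R$, we may therefore assume $(M/tM)^{**}\cong R$. Then $M/tM$ is an ideal $I$ contained in no prime of height one. It suffices to show $I=R$, for then $M$ is free by Nakayama's lemma.

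Suppose instead that $\mathfrak p$ is a minimal prime of $I$. Then $M_B=M\otimes_AB$ is reflexive and admissible. It is not free, because $I_\mathfrak p$ is not principal. By Lemma 2.1(a), its formal line bundle is nontrivial. Lemma 2.2 and condition 2 force $\operatorname{ht}\mathfrak p=2$.

**Step 1. $M_B$ is invertible outside $V(\mathfrak mB)$.**

The noninvertible locus of $M_P$ has dimension at most one. So it suffices to show that $A_Q$ is regular whenever $Q\subset P$, $\dim A_P/QA_P=1$ and $\mathfrak p\not\subset Q$.

Choose $a\in\mathfrak p\setminus Q$. Then
$$(\sigma+tg)\,t^k\in Q+aA$$
for some $\sigma\in R\setminus\mathfrak p$, $g\in A$ and $k\ge1$. Put
$$s=\sigma^{k+1},\qquad A'=R[[z]]/(a-sz),\qquad W=A'[[u]],$$
and map $A\to W$ by $t\mapsto\sigma u$. Let $W_0$ be the localization of $W$ at $(\mathfrak p,z,u)$. The map $A_P\to W_0$ is an isomorphism on completions, hence faithfully flat. Choose a prime $Q'$ of $W_0$ over $Q$.

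Dividing the relation above by $s$ shows that $Q'$ contains a series $(1+ug)u^k-zh$ with $h\in W$. Apply Weierstrass preparation over the $z$-adically complete ring $A'$ [Ell, Theorem 1.3]. It shows that $(W_0)_{Q'}$ has the same completion as a local ring of $A'[u]$ over $Q'\cap A'$.

The prime $Q'\cap A'$ does not contain $a$. It is therefore a nonmaximal prime of the two-dimensional normal ring $S_{a,s}$, hence a regular point. So $(W_0)_{Q'}$ is regular, and by flat descent so is $A_Q$.

**Step 2. The formal line bundle of $M_B$ is trivial.**

Represent $M_B$ by an effective Weil divisor $D$. Discard the components of the form $\mathfrak rB$ with $\mathfrak r$ a prime of $S$. This changes the bundles on the $U_n$ only by a pullback from $U$. The remaining components dominate $\operatorname{Spec}S$.

Choose $0\neq f\in B$ vanishing on $D$. By pseudo-rationality there is a normal proper birational $S$-scheme $X$, with $H^1(X,\mathcal O_X)=0$, on which the ideal of coefficients of $f$ is invertible. As in Section 5, $X_B$ is normal. Let $D'\subset X_B$ be the strict transform of $D$. We claim that $D'$ is Cartier.

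Outside $V(\mathfrak m)$ this is Step 1. Let $x$ be a point of the closed fibre of $X$, and put $\kappa=S/\mathfrak m$.

If $\dim\mathcal O_{X,x}\le1$, then $X_B$ is regular above $x$, because $\mathcal O_{X,x}$ and the fibre $\kappa(x)\otimes_\kappa\kappa[[t]]$ are regular.

If $\dim\mathcal O_{X,x}=2$, then $\kappa(x)$ is finite over $\kappa$, and the fibre is $\operatorname{Spec}\kappa(x)[[t]]$. Let $c$ generate the ideal of coefficients of $f$ at $x$. Then $f/c$ vanishes on $D'$ and is nonzero on the fibre. So $D'$ misses the generic point of the fibre. It is thus Cartier at every proper generization of the closed point of the fibre. By Lemma 2.5 it is Cartier at that point too.

Since $H^1(X,\mathcal O_X)=0$, the line bundle $\mathcal O(D')$ modulo $t^n$ is pulled back from $X$, for every $n$. Hence $M_B|_{U_n}$ is pulled back from $U$. It is trivial because $M_B|_U$ is trivial.

This contradiction proves $I=R$ and completes the proof of Theorem A. ∎

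## 7. Proof of Theorem C

### Excellent rings

Let $\Lambda$ be an excellent strictly henselian UFD. We claim that every smooth $\Lambda$-algebra $F$ is factorial at each point of its closed fibre. Related results for varieties appear in [BGS].

We use induction on the relative dimension $n$. The case $n=0$ is clear. For $n>0$, we may assume that $F$ is a domain, is étale over $\Lambda[t_1,\dots,t_n]$, and has irreducible closed fibre. Let $M$ be reflexive of rank one. Choose an exact sequence
$$0\to M\to F^b\to F^c\to N\to0 .$$

The residue field of $\Lambda$ is infinite. So we can choose $\lambda\in\Lambda$ such that $V(t_1-\lambda)$ meets the closed fibre, say at $y$, and $t_1-\lambda$ avoids every associated prime of $N$ whose closure meets that fibre. Then $M_y/(t_1-\lambda)M_y$ is the kernel of a map of free modules over $F_y/(t_1-\lambda)$. It is therefore reflexive of rank one, and free by induction.

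Thus $M$ is free at $y$, and hence at the generic point of the closed fibre. The Ramanujam–Samuel theorem [EGA, 21.14.1] says that, on a smooth scheme over a local ring with normal completion, a divisor that is principal at the generic point of an irreducible closed fibre is locally principal along that fibre. This proves the claim.

Now let $R$ be excellent and geometrically factorial, and put $\Omega=R[[t]]^{sh}$. This is a Noetherian normal domain, and $R\to\Omega$ is regular. Let $f\in\Omega$ be irreducible, and suppose $f\mid gh$.

By Popescu's theorem [St, Tag 07GC], this relation comes from a smooth $R$-algebra. It therefore comes from a local ring of a smooth $R^{sh}$-algebra at a point of its closed fibre. That ring is a UFD by the claim. So $f=f_1f_2$ with $f_1\mid g$ and $f_2\mid h$. In $\Omega$ one of the $f_i$ is a unit, so $f$ is prime. Hence $\Omega$ is a UFD.

### The counterexample

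The construction follows the method of Nagata and of Heinzer–Rotthaus–Wiegand [HRW]. Choose $\sigma,\tau\in x\mathbb C[[x]]$ algebraically independent over $\mathbb C(x)$. Put
$$v'=v-\sigma,\qquad y'=y-\tau,\qquad f=v'y'^2\in\mathbb C[y,v][[x]].$$
Let $f_n=(f-f_{<n})/x^n$, where $f_{<n}$ is the truncation of $f$ below degree $n$ in $x$. Put $F=\mathbb C[x,y,v,f_0,f_1,\dots]$, and let $V$ be the discrete valuation ring $\mathbb C(x,\sigma,\tau)\cap\mathbb C[[x]]$.

The inclusion $F\subset V[y,v]$ is an isomorphism modulo $x$. It is also flat after inverting $x$. Indeed, $F[1/x]=\mathbb C[x^{\pm1},y,v][v'y'^2]$, and $V[y,v][1/x]$ is a localization of the polynomial ring $\mathbb C[x^{\pm1},y,v][v',y']$.

Thus the higher Tor functors of $V[y,v]$ vanish on $x$-power torsion modules and on $F[1/x]$-modules. So the inclusion is flat. By faithful flatness, $F_0=F_{(x,y,v)}$ is Noetherian. Its completion is $\mathbb C[[x,y,v]]$. Define
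$$R=F_0[z]/(z^2-f),\qquad\mathfrak p=(x,y,z).$$

The ring $R[1/x]$ is a localization of $\mathbb C[x,y,v,z]$. The ring $R/xR$ is a localization of the domain $\mathbb C[y,v,z]/(z^2-vy^2)$. So $R$ is a three-dimensional Cohen–Macaulay ring that is regular outside $V(\mathfrak p)$. It is a UFD by Nagata's criterion.

**$R$ is geometrically factorial.** A rank-one reflexive module over $R^{sh}=R^h$ is invertible outside $V(\mathfrak p)$. By faithful flatness it suffices to show $\operatorname{Pic}Y=0$, where $Y=\operatorname{Spec}\widehat R\setminus V(\mathfrak p)$.

The normalization of $\widehat R$ is $\mathbb C[[x,y',r]]$, with $v'=r^2$ and $z=ry'$. The conductor is generated there by $y'$. Over $Y$, the conductor square consists of
$$Y'=\operatorname{Spec}\mathbb C[[x,y',r]]\setminus V(x,y'),\quad Z'=\operatorname{Spec}\mathbb C[[x,r]][1/x],\quad Z=\operatorname{Spec}\mathbb C[[x,r^2]][1/x].$$
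It gives an exact sequence
$$\mathcal O(Y')^\times\times\mathcal O(Z)^\times\to\mathcal O(Z')^\times\to\operatorname{Pic}Y\to\operatorname{Pic}Y'\times\operatorname{Pic}Z=0 .$$
The first map is onto, since $\mathcal O(Z')^\times=x^{\mathbb Z}\cdot\mathbb C[[x,r]]^\times$. So $\operatorname{Pic}Y=0$.

**$R[[t]]$ is not a UFD.** This follows from Theorem B, because the completion $\mathbb C(v)[[x,y',z]]/(z^2-v'y'^2)$ of $R_\mathfrak p$ is not normal. Here is also a direct proof.

By Weierstrass preparation in $x$, the series $x^2-v't^2$ is associate to
$$G=x^2+\alpha x+\beta\in R[[t]],\qquad\alpha,\beta\in t^2\,\mathbb C[v][[t]],\quad\beta\equiv-vt^2\pmod{t^3}.$$
Since $x$ is prime in $R$, a proper factorization of $G$ could be written as $(x+bt+\cdots)(x-bt+\cdots)$, with $b^2\equiv v\pmod x$. This is impossible, because $v$ lies in the maximal ideal of $R/xR$ but not in its square. So $G$ is irreducible.

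Let $\bar R$ be the $x$-adic completion of $R$. By [Ell, Lemma 3.4], $R[[t]]/(G)=\bar R[[t]]/(G)$. In this ring
$$(xy'-zt)(xy'+zt)=y'^2(x^2-v't^2)=0 .$$
Neither factor is zero, since $x^2\nmid xy'$ in $\bar R$. So $G$ is not prime. ∎

**Remark 7.1.** Theorem 1.1 of [P] asserts that a Noetherian $\mathbb Q$-UFD of dimension at most three has a factorial power series ring if it satisfies $(S_3)$ and $\overline{q^2}\subset q$ for all parameter ideals $q$ of its height-two localizations. The ring above satisfies these hypotheses, so normality of the completion cannot be omitted.

Only $R_\mathfrak p$ needs checking. After a faithfully flat extension it becomes $\kappa[[x,\xi,\eta]]/(\xi\eta)$, the fibre product of two regular rings $T_1,T_2$ over $\kappa[[x]]$. Let $q=(g,h)$, labelled so that $g$ generates $q\kappa[[x]]$, and let $c\in\overline{q^2}$.

By [LT, Corollary 5.4], $c=a_ig+b_ih$ in $T_i$, with $a_i,b_i\in\overline{qT_i}$. In $\kappa[[x]]$ this gives $b_1-b_2=\gamma g$ and $a_1-a_2=-\gamma h$ for some $\gamma$. Replace $(a_1,b_1)$ by $(a_1+\gamma h,\,b_1-\gamma g)$. The coefficients now glue, so $c\in q$.
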